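\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Not}[Thm]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde{M}}

\begin{document}

\title{Excision in \textit{K}-theory with foliated control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a foliated control theorem, of the kind found by Farrell and Jones for one-dimensional leaves, for every smooth foliation of a closed manifold. If a homotopy equivalence is bounded along the leaves and sufficiently small across them, then its Whitehead torsion is assembled from the images of the fundamental groups of the leaves. Nothing is assumed about the geometry of the leaves or the dynamics of the foliation. The underlying algebraic statement fails for flows on infinite-dimensional compact spaces.
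\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Controlled algebra is the main tool for proving that the assembly map in algebraic $K$-theory is surjective, which is the $K$-theoretic part of the Borel conjecture. The decisive step is usually an excision theorem for morphisms that are controlled differently in two complementary directions. Carlsson and Goldfarb \cite{CG19} prove such theorems in $G$-theory for the base and fibre directions of a product. Farrell and Jones \cite{FJ86} used the directions along and across the orbits of a flow. In this paper the two directions are those along and across an arbitrary foliation. We first recall what is known in this setting.
\medskip
\begin{itemize}
\item When the leaves are points, a sufficiently small homotopy equivalence is simple. This is due to Chapman, Ferry and Quinn \cite{Ch,Fe,Qu}, and it contains the topological invariance of Whitehead torsion. \medskip
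\item When the leaves have dimension one, it suffices that the equivalence be bounded along the leaves and small across them. This is the foliated control theorem of Farrell and Jones \cite{FJ86,FJ88,FJ91}, see also \cite{BFJR}. It rests on coverings of bounded multiplicity by long thin cells, which are now available for finite-dimensional flow spaces in general \cite{KR}. Farrell and Jones also treated hyperbolic leaves \cite{FJ87}. \medskip
\item In bounded $K$-theory, coverings of bounded multiplicity are supplied by finite asymptotic dimension \cite{Ba03,CG04}. Finite decomposition complexity \cite{RTY} is an iterated form of this hypothesis, and finite dynamic asymptotic dimension \cite{GWY} is its analogue for groupoids. \medskip
\item At the level of traces, two recent preprints \cite{O1,O2} on the Bass conjecture replace dimension hypotheses by the exponential growth bound that holds in any graph of bounded degree. They concern cycles with complex coefficients and not $K$-theory classes themselves.
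\end{itemize}

\medskip

A general foliation has no coverings of the required kind, and its leaves satisfy no curvature condition that would allow a reduction to the geodesic flow. These are the steps we take in their place.
\medskip
\begin{itemize}
\item We replace geodesics by all paths of bounded speed. Every bounded automorphism can be transferred to this flow space, where it acquires foliated control. The transfer is a variant of the one for homotopy actions due to Bartels and L\"uck \cite{BL}. \medskip
\item The space of paths is infinite-dimensional, and foliated control over it has no consequences by itself. However, stretching the directions transverse to the leaves turns the manifold into a graph whose degree is bounded independently of the amount of stretching. For such a graph we cover the space of paths by just \emph{two} long sets, in each of which a path can travel only a bounded distance in a prescribed time. \medskip
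\item The construction of these two sets is probabilistic. From \cite{O1,O2} we take the idea of playing a factorially small quantity against the exponential number of paths, and from \cite{O2} the use of exponential weights to select a centre for an averaged path. Random thresholds were used for a similar purpose by Lindenstrauss and Weiss \cite{LW}, and our sampling rule is that of Kleinberg and Tardos \cite{KT}. \medskip
\item Each cut in controlled algebra loses a constant factor of control, so it is important that two sets require only one cut. We carry it out with the idempotent introduced by Pedersen \cite{Pe}.
\end{itemize}

\medskip

The main results are Theorems \ref{T:fol} and \ref{T:tors}. For a smooth foliation of a closed manifold $M$ and any bound $\alpha$ along the leaves, there is $\eps>0$ such that every $(\alpha,\eps)$-controlled class in $K_1(R[\pi_1M])$ is assembled from subgroups of the images of the fundamental groups of the leaves. If, for example, the leaves are simply connected, then $(\alpha,\eps)$-controlled $h$-cobordisms have no torsion and every leafwise homotopy equivalence is simple (Corollary \ref{C:simple}). Example \ref{E:inf} shows that finite dimensionality is needed.

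We do not prove the Borel conjecture: for the foliation with one leaf our theorems say nothing. We also do not treat $L$-theory or higher $K$-groups. Finally, we use the images of the fundamental groups of the leaves, so the results of Farrell and Jones remain sharper for a flow with closed orbits that represent nontrivial torsion elements of $\pi_1M$.

\section{Geometric modules and the assembly map}

Throughout the paper $\Gamma$ is a group and $R$ is an associative ring with unit.

\begin{Def}
A \emph{geometric module} over a $\Gamma$-set $Z$ is a free $R$-module whose basis is a free $\Gamma$-set with finitely many orbits, together with a $\Gamma$-map from the basis to $Z$. Morphisms are $R[\Gamma]$-linear maps. The \emph{support} of a morphism is the set of pairs $(z,z')$ such that some matrix entry from a basis element over $z$ to one over $z'$ is nonzero.

An isomorphism is \emph{controlled} by a relation $E\subset Z\times Z$ if it and its inverse have supports in $E$. When $Z$ is a metric space and $E=\{d(z,z')\le r\}$, we say it is \emph{bounded by} $r$.
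\end{Def}

A \emph{family} $\mathcal F$ is a nonempty set of subgroups closed under conjugation and passage to subgroups. We say a class is \emph{assembled from $\mathcal F$} if it lies in the image of the assembly map
\[
H_1^\Gamma(E_{\mathcal F}\Gamma;\mathbf K_R)\longrightarrow K_1(R[\Gamma])
\]
of \cite{DL}, where $\mathbf K_R$ is nonconnective $K$-theory. The class $[-1]$ is always assembled, so we may ignore signs and permutations of bases.

We need one theorem from controlled algebra, the algebraic thin $h$-cobordism theorem. See \cite[section 2]{Ba16} and \cite[Theorem 5.3]{BL}.

\begin{Thm}\label{T:thin}
Let $\Sigma$ be a finite-dimensional simplicial complex with the $\ell^1$-metric and a simplicial $\Gamma$-action whose isotropy groups belong to $\mathcal F$. There is $\eta>0$ such that the class of every automorphism of a geometric module over $\Sigma$ that is bounded by $\eta$ is assembled from $\mathcal F$.
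\end{Thm}

The following standard lemma converts chain equivalences into isomorphisms. Its constant does not depend on the lengths of the complexes.

\begin{Lem}\label{L:cone}
There is an absolute constant $c_0$ with the following property. Let $f\colon P\to P'$ be a chain equivalence of finite complexes of geometric modules. Suppose the differentials, $f$, a homotopy inverse, and the two homotopies have supports in a reflexive relation $E$. Then the torsion of $f$ is represented by an isomorphism
\[
P_{\mathrm{even}}\oplus P'_{\mathrm{odd}}\longrightarrow P_{\mathrm{odd}}\oplus P'_{\mathrm{even}}
\]
controlled by the $c_0$-fold composite of $E$.
\end{Lem}

\begin{proof}
Write $1-gf=dh+hd$ and $1-fg=dk+kd$. On the mapping cone, with differential $\partial(a,b)=(-da,fa+db)$, put $s_0(a,b)=(gb-ha,kb)$. Then $u=\partial s_0+s_0\partial$ sends $(a,b)$ to $(a,b+(kf-fh)a)$, so $u^{-1}=2-u$ and $s_1=s_0u^{-1}$ is a contraction. The contraction $s=s_1\partial s_1$ has $s^2=0$. Hence $(\partial+s)^2=1$, and the restriction of $\partial+s$ to the odd part is the required isomorphism.
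\end{proof}

We identify a connected graph with its vertex set, equipped with the path metric. Suppose $\Gamma$ acts on a graph $X$. For $\rho>0$, let $\Gamma_\rho(x)$ be the subgroup generated by all $\gamma$ with $d(x,\gamma x)\le\rho$. Let $\mathcal F_\rho$ be the family of subgroups of the groups $\Gamma_\rho(x)$, $x\in X$. Sections \ref{S:transfer} to \ref{S:excision} are devoted to the following statement.

\begin{Thm}\label{T:graph}
For every $D\ge1$ there is $\rho=\rho(D)$ with the following property. Let $X$ be a connected graph of degree at most $D$ with a $\Gamma$-action that is free on vertices and has finitely many orbits. If $\phi$ is an automorphism of a geometric module over $X$ bounded by $1$, then $[\phi]$ is assembled from $\mathcal F_\rho$.
\end{Thm}

\section{Transfer to the space of paths}\label{S:transfer}

\begin{Def}
A \emph{path} in a connected locally finite graph $X$ is a right-continuous step function $y\colon\RR\to X$ whose jumps in any interval of length $\ell$ have total size at most $20(\ell+1)$. In particular,
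\[
d(y(s),y(t))\le 20(|s-t|+1).
\]
The space $Y(X)$ of paths has the metric and the flow
\[
d(y,y')=\int e^{-|t|}d(y(t),y'(t))\,dt,\qquad (\Phi_ty)(s)=y(s+t).
\]
A pair $(y,y')$ is \emph{$(\alpha,\eps)$-close} if $d(\Phi_ty,y')\le\eps$ for some $|t|\le\alpha$. An automorphism controlled by this relation is an \emph{$(\alpha,\eps)$-automorphism}.
\end{Def}

The flow is continuous, and $\Phi_t$ is $e^{|t|}$-Lipschitz. So the ends of a chain of $k$ pairs that are $(\alpha,\eps)$-close are $(k\alpha,ke^{k\alpha}\eps)$-close. By Helly's selection theorem, closed bounded subsets of $Y(X)$ are compact. In the situation of Theorem \ref{T:graph}, the action of $\Gamma$ on $Y(X)$ is free, isometric and cocompact, and it commutes with the flow.

\begin{Thm}\label{T:transfer}
Let $X$ and $\phi$ be as in Theorem \textup{\ref{T:graph}}, and let $\alpha_0=2c_0$. For every $\eps>0$ there is an $(\alpha_0,\eps)$-automorphism of a geometric module over $Y(X)$ whose class equals $[\phi]$ modulo $[-1]$.
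\end{Thm}

\begin{proof}
Fix $\eps'>0$ with $c_0e^{\alpha_0}\eps'\le\eps$, and a large number $T$. A \emph{word} is a sequence $(x_0,t_0)\cdots(x_m,t_m)$ of vertices $x_i$ and durations $t_i\in[0,1]$ such that
\begin{itemize}
\item $t_0=1$ and $\sum t_i\le T$,
\item $d(x_i,x_{i+1})\le2$ for all $i<m$,
\item $\max(t_i,t_{i+1})=1$ whenever $i+1<m$.
\end{itemize}
Two words are identified if they agree after all entries of duration zero are deleted. Repeated vertices are not merged. Let $Z_x$ be the space of words with $x_0=x$. Since $m\le2T+1$, this space is a finite union of convex polytopes lying in orthants that are glued along coordinate faces. So it is a compact polyhedron. Write $[z]_u$ for the result of cutting a sequence $z$ off at time $u$. Letting $u$ decrease from $T$ to $1$ contracts $Z_x$ to a point.

For vertices $x,x',x''$ at pairwise distances at most $2$, define
\begin{align*}
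F_{x'x}&\colon Z_x\to Z_{x'}, & F_{x'x}(z)&=[(x',1)\,z]_T,\\
H_s&\colon Z_x\to Z_{x''}, & H_s(z)&=[(x'',1)(x',s)\,z]_T,\qquad 0\le s\le1.
\end{align*}
Then $H$ is a homotopy from $F_{x''x}$ to $F_{x''x'}F_{x'x}$.

A word $z$ of total duration $u$ defines a step function on $[0,u)$. Extend it by $x_0$ to negative times, and to the right by repeating its values on $[u-1,u)$ periodically. Translate the result so that the time $T/2$ becomes the origin, and call it $y_z$. In an interval of length $\ell$ the word contributes jumps of total size at most $4(\ell+1)$, and the periodic part at most $16(\ell+1)$. So $y_z$ is a path, and it depends continuously on $z$. The paths $y_{H_s(z)}$ and $\Phi_{-1-s}\,y_z$ agree on $[2-T/2,T/2)$, and so do $y_{F_{x'x}(z)}$ and $\Phi_{-1}y_z$. We choose $T$ so large that any two paths which agree on this interval are at distance less than $\eps'/2$.

Triangulate the spaces $Z_x$ finely, and let $C_x$ be the simplicial chain complex. The inclusion $\iota$ of $C_x$ in the singular complex has an augmentation-preserving homotopy inverse $\pi$. Both $\pi$ and a homotopy $\iota\pi\simeq1$ can be chosen to enlarge supports by at most a fixed multiple of the mesh. Since $\Gamma$ acts freely on $X$, all these choices can be made equivariantly. Put $f_{x'x}=\pi\,(F_{x'x})_\#\,\iota$. The homotopy $\iota\pi\simeq 1$ and the prism operator of $H$ give chain homotopies
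\[
f_{x''x'}f_{x'x}\simeq f_{x''x}.
\]
Place each simplex at the path $y_z$ of its barycentre $z$. There are finitely many orbits of triples $(x,x',x'')$, and all the maps involved are uniformly continuous. So for a sufficiently small mesh the differentials, the maps $f_{x'x}$ and these homotopies are supported on $(2,\eps')$-close pairs.

Let $V=\bigoplus_xV_x$ be the module on which $\phi$ acts. Then $P=\bigoplus_xV_x\otimes C_x$ is a finite complex of geometric modules over $Y(X)$. For an endomorphism $a$ of $V$ supported on pairs at distance at most $2$, let $\tr(a)=\sum a_{x'x}\otimes f_{x'x}$. This is additive in $a$. If $a$ and $b$ are supported on pairs at distance at most $1$, then $\tr(a)\tr(b)\simeq\tr(ab)$. It follows that
\[
\phi^\sharp=1+\tr(\phi-1)\quad\text{and}\quad 1+\tr(\phi^{-1}-1)
\]
are homotopy inverse chain maps, with all data supported on $(2,\eps')$-close pairs.

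Since each $Z_x$ is contractible, the augmentation $P\to V$ is a chain equivalence. It intertwines $\phi^\sharp$ with $\phi$, so the torsion of $\phi^\sharp$ is $[\phi]$ modulo $[-1]$. Now apply Lemma \ref{L:cone} with $P'=P$.
\end{proof}

\section{Markers for paths in graphs of bounded degree}

In this section $Q$ is a finite connected graph of degree at most $D$. Our goal is the following theorem. The two sets mentioned in the introduction are $\{h>0\}$ and $\{h<L\}$.

\begin{Thm}\label{T:height}
For all $D,L\ge1$ there is $\rho_0=\rho_0(D,L)$ with the following property. For every $Q$ and every $S>0$ there is a continuous function $h\colon Y(Q)\to[0,L]$ such that, for every path $y$,
\begin{enumerate}
\item $|h(\Phi_ty)-h(y)|\le|t|$ for all $t$,
\item if $I$ is an interval of length at most $S$ on which $t\mapsto h(\Phi_ty)$ omits the value $0$ or omits the value $L$, then $\diam y(I)\le\rho_0$.
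\end{enumerate}
\end{Thm}

\begin{Not}
The letter $C$ denotes constants that depend only on $D$ and may change from line to line. The integer $K$ is large, and how large never depends on $Q$. Put
\[
\tau=K^{-1/3},\qquad\beta=2\log(D+1),\qquad\lambda=80\beta.
\]
A ball of integer radius $n$ in $Q$ has at most $(D+1)^n$ vertices.

A \emph{lattice path} is a function $w\colon[-2K,3K)\to Q$ that is constant on each interval $[i,i+1)$, $i\in\ZZ$, and has jumps of size at most $60$. There are at most $e^{CK}$ lattice paths with a given value $w(0)$.
\end{Not}

Let $\kappa(t)=K^{-1}\max(0,1-|t|/K)$. For a path or lattice path $y$, a vertex $v$ and a time $s\in[-K,2K]$, define
\[
f_y(v,s)=\int\kappa(t-s)\,d(v,y(t))\,dt,\qquad
\mu_y(v,s)=\frac{e^{-\beta f_y(v,s)}}{\sum_{v'}e^{-\beta f_y(v',s)}}.
\]
Let $\mu^*_y(v)$ be the maximum of $\mu_y(v,s)$ over these $s$. We have $|f_y(v,s)-d(v,y(0))|\le CK$. Also $f_y$ is $C$-Lipschitz in $s$, because $\int\kappa'=0$ and $|\kappa'|\le K^{-2}$. Therefore
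\begin{gather}
\mu^*_y(v)\le\exp\big(CK-\beta\, d(v,y(0))\big),\label{e:decay}\\
|\log\mu_y(v,s)-\log\mu_y(v,s')|\le C|s-s'|,\qquad \sum_v\mu_y^*(v)\le CK.\label{e:lip}
\end{gather}
A lattice path $w$ is a \emph{rounding} of a path $y$ if $d(w(t),y(t))\le40$ for all $t\in[-2K,3K)$. In that case
\begin{equation}\label{e:crude}
e^{-\lambda}\mu_y\le\mu_w\le e^{\lambda}\mu_y.
\end{equation}
At any polynomial number of vertices, a suitable rounding does much better.

\begin{Lem}\label{L:round}
Let $K$ be large. For every path $y$ and every set $H$ of at most $K^4$ vertices there is a rounding $w$ of $y$ with
\[
|\log\mu_w(v,s)-\log\mu_y(v,s)|\le\tau\qquad\text{for all }v\in H,\ s\in[-K,2K].
\]
\end{Lem}

\begin{proof}
Let $w$ take the value $y(i+U_i)$ on $[i,i+1)$, where the $U_i$ are independent and uniform in $[0,1)$. This is always a rounding. Fix $s$. The difference $\Delta(v)=f_w(v,s)-f_y(v,s)$ is the sum of at most $2K+1$ independent terms
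\[
\int_i^{i+1}\kappa(t-s)\big(d(v,y(i+U_i))-d(v,y(t))\big)\,dt,
\]
each of absolute value at most $40/K$. The expectation of a term is unchanged if $\kappa(t-s)$ is replaced by $\kappa(t-s)-\kappa(i-s)$, so it has absolute value at most $40/K^2$. Hoeffding's lemma now gives
\[
\mathbb E\exp\big(\pm\sqrt K\,\beta\Delta(v)\big)\le C.
\]
We have
\[
\log\mu_w(v,s)-\log\mu_y(v,s)=-\beta\Delta(v)-\log W,\qquad W=\sum_{v'}\mu_y(v',s)e^{-\beta\Delta(v')},
\]
and $\mathbb E\,W^{\pm\sqrt K}\le C$ by Jensen's inequality. By Markov's inequality, the difference of the logarithms exceeds $\tau/2$ in absolute value with probability at most $C\exp(-K^{1/6}/4)$. So for some $w$ this happens for no $v\in H$ and no $s\in K^{-1}\ZZ\cap[-K,2K]$. The remaining times are covered by \eqref{e:lip}.
\end{proof}

The next proposition assigns labels to a path in such a way that few labels are used per unit of time.

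\begin{Prop}\label{P:select}
Let $\delta>0$, and let $K$ be large in terms of $D$ and $\delta$. There are a number $r=r(D,K)$, a finite set $\Pi$, vertices $v_p$, and continuous functions $a_p\colon Y(Q)\to[0,1]$ for $p\in\Pi$, such that for every path $y$
\begin{enumerate}
\item $a_p(y)=1$ for some $p$,
\item $a_p(y)>0$ implies $d(v_p,y(0))\le r$,
\item at most $\delta K$ indices $p$ have $a_p(\Phi_ty)>0$ for some $t\in[0,K]$.
\end{enumerate}
\end{Prop}

\begin{proof}
By \eqref{e:decay} and the bound on the sizes of balls, there is a number $u_0=e^{-CK}$ such that $\sum_v\min(u_0,\mu_w^*(v))\le e^{-\lambda}/2$ for every lattice path $w$. Give $\Omega=Q\times[u_0,3]$ the product $|\cdot|$ of counting measure and Lebesgue measure. For a function $m\ge0$ on $Q$ put
\[
A(m)=\{(v,u)\in\Omega\mid u\le m(v)\}.
\]
Then $|A(m)|\le\sum_v m(v)$, and
\begin{equation}\label{e:area}
|A(m)|\ge\sum_vm(v)-e^{-\lambda}/2\qquad\text{if }m\le\mu^*_w.
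\end{equation}

Let $\Pi$ be a Poisson process of intensity $K^2$ on $\Omega$, with points $p=(v_p,u_p)$. Order its points by independent uniform marks in $[0,1]$. For a lattice path $w$ define the functions
\[
m^{\pm}_\sigma(v)=\max_{0\le s\le\sigma}\mu_w(v,\pm s),
\]
where $\sigma\in[0,2K]$ for the plus sign and $\sigma\in[0,K]$ for the minus sign. They increase continuously with $\sigma$. Call $p$ a \emph{candidate} for a given sign if, for some $\sigma$, it lies in $A(e^{2\tau}m^\pm_\sigma)$ while no earlier point lies in $A(e^{-2\tau}m^\pm_\sigma)$. Call $w$ \emph{bad} if one of the following happens:
\begin{itemize}
\item[(a)] $A(e^{-\lambda}\mu_w(\cdot,0))$ contains no point of $\Pi$,
\item[(b)] $A(e^{2\lambda+1}\mu_w^*)$ contains more than $K^4$ points,
\item[(c)] for one of the signs there are more than $\delta K/2$ candidates.
\end{itemize}
By \eqref{e:area}, the probability of (a) is at most $\exp(-e^{-\lambda}K^2/2)$. The number of points in (b) is Poisson with mean at most $CK^3$, so (b) has probability at most $\exp(CK^3-K^4)$.

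To estimate (c), fix a sign and omit it. The points, listed in order, form an initial segment of an infinite sequence of independent uniform points of $\Omega$. It suffices to count candidates in this sequence. At any stage let $J$ be the set of $\sigma$ for which $A_\sigma=A(e^{-2\tau}m_\sigma)$ contains none of the points seen so far. It is an initial interval. Put
\[
U=\bigcup_{\sigma\in J}A_\sigma,\qquad U'=\bigcup_{\sigma\in J}A(e^{2\tau}m_\sigma).
\]
The next point is a candidate exactly when it falls in $U'$, and otherwise $J$ does not change. Suppose $J\ne\emptyset$, and let $M=\sum_v\sup_{\sigma\in J}m_\sigma(v)$, so that $1\le M\le CK$. By \eqref{e:area},
\[
|U|\ge M/4\ge1/4,\qquad |U'\setminus U|\le5\tau M\le20\tau|U|.
\]

If the next point falls in $A_\sigma$, the new set $U$ is contained in $A_\sigma$. If it falls in $A_0$, the new set is empty. Since $|A_\sigma|$ is continuous in $\sigma$, a uniform point of $U$ therefore multiplies $|U|$ by a factor that is stochastically dominated by a uniform variable in $[0,1]$. Hence each candidate multiplies $|U|^{1/\tau}$ by a factor whose conditional expectation is at most $20\tau+\tau$. If there are more than $k$ candidates, then $|U|\ge1/4$ after the first $k$ of them. By Markov's inequality this has probability at most
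\[
(CK)^{1/\tau}(21\tau)^k.
\]
For $k=\lfloor\delta K/2\rfloor$ and large $K$ this is less than $K^{-\delta K/7}$. So $w$ is bad with probability at most $K^{-\delta K/8}$.

Whether $w$ is bad depends only on the marked points in $A(e^{2\lambda+1}\mu_w^*)$. By \eqref{e:decay} and the lower bound $u\ge u_0$, these lie over the ball of radius $CK$ about $w(0)$. So each of these finitely many events is mutually independent of all but at most $e^{CK}$ others. The Lov\'asz Local Lemma \cite{AS} states that finitely many events of probability at most $q$, each mutually independent of all but $n$ others, can be avoided simultaneously if $eq(n+1)\le1$. It applies for large $K$, and we fix an ordered set $\Pi$ for which no lattice path is bad.

For a path $y$ put
\begin{gather*}
l_p(y)=\tau^{-1}\log\Big(u_p^{-1}\max_{|s|\le K}\mu_y(v_p,s)\Big),\\
a_p(y)=\max\Big(0,\ \min\big(1,\ 1+l_p(y),\ \min_{p'<p}(1-l_{p'}(y))\big)\Big).
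\end{gather*}
These functions are continuous. Since (a) fails for a rounding of $y$, inequality \eqref{e:crude} shows that $l_p(y)\ge0$ for some $p$. The first such $p$ has $a_p(y)=1$, which proves (1). If $a_p(y)>0$, then $\mu_y^*(v_p)\ge e^{-\tau}u_0$, and (2) follows from \eqref{e:decay}.

For (3), let $H$ be the set of the vertices $v_p$ with $p\in A(e^{\lambda+1}\mu_y^*)$. Since (b) fails for every rounding, $|H|\le K^4$. Choose $w$ by Lemma \ref{L:round}. Suppose $a_p(\Phi_ty)>0$ with $t\in[0,K]$. Then $l_p(\Phi_ty)>-1$, so $v_p\in H$ and
\[
u_p\le e^{2\tau}\max_{|s-t|\le K}\mu_w(v_p,s)=e^{2\tau}\max\big(m^-_{K-t}(v_p),\,m^+_{K+t}(v_p)\big).
\]
Let $m$ be whichever of $m^-_{K-t}$ and $m^+_{K+t}$ is larger at $v_p$. An earlier point $p'\in A(e^{-2\tau}m)$ would have $v_{p'}\in H$ by \eqref{e:crude}. It would then have $l_{p'}(\Phi_ty)\ge1$, which is impossible. So $p$ is a candidate for $w$, and there are at most $\delta K$ of those.
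\end{proof}

Now we turn the changes of labels into a sparse set of marked times. A label can fade out at any rate, so all time scales up to $S$ have to be used.

\begin{proof}[Proof of Theorem \textup{\ref{T:height}}]
Apply Proposition \ref{P:select} with $K\ge L$ and a number $\delta$, depending only on $L$, that is chosen below. Put
\[
\rho_1=2r+1000K,\qquad\rho_0=3\rho_1,\qquad S_j=2^jK,\qquad\theta_j=\frac1{200(j+1)^2}.
\]
Fix a smooth function $\chi\ge0$ with support in $[-1,1]$ and integral $1$. Let $\chi_j(t)=\chi(t/S_j)/S_j$, and let $c=\max(1,\int|\chi''|)$. For a path $y$ define functions of time by
\[
e_{p,-1}(t)=\max_{|s-t|\le K}a_p(\Phi_sy),\qquad e_{p,j}=\chi_j*e_{p,j-1}\quad(j\ge0).
\]
They take values in $[0,1]$ and satisfy
\begin{equation}\label{e:smooth}
\sum_pe_{p,j}\le2\delta K\quad(j\ge-1),\qquad |e''_{p,j}|\le c/S_j^2\quad(j\ge0).
\end{equation}
Put $\omega_j=\theta_j^2/c$ and
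\[
r_j(t)=\max_{|s|\le10S_j}\int_0^1d\big(y(t+\sigma),y(t+s+\sigma)\big)\,d\sigma.
\]
Call $t$ a \emph{mark} of $y$ if, for some $p$ and some $j\ge0$ with $S_j\le S$,
\[
|e'_{p,j}(t)|\ge\theta_j/S_j,\qquad e_{p,j}(t)\in\omega_j\ZZ,\qquad r_j(t)\le\rho_1+40.
\]
Call $t$ a \emph{weak mark of type $(p,j)$} if
\[
|e'_{p,j}(t)|>\theta_j/(2S_j),\qquad\dist(e_{p,j}(t),\omega_j\ZZ)<1/S_j,\qquad r_j(t)<\rho_1+41.
\]
These notions commute with the flow. The paths with a mark at $0$ form a closed set, contained in the open set of paths with a weak mark at $0$. Choose a continuous function $b\colon Y(Q)\to[0,1]$ that is $1$ on the first set and $0$ outside the second, and put
\[
h(y)=\max_{s\in\RR}\big(L\,b(\Phi_sy)-|s|\big).
\]
This is a continuous function into $[0,L]$ that satisfies (1). If $h(\Phi_ty)<L$, then $t$ is not a mark. If $h(\Phi_ty)>0$, then $t$ is within $L$ of a weak mark. So (2) follows from two claims about compact intervals $I$.

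\medskip
\textit{Claim 1. If $|I|\le S$ and $I$ contains no mark, then $\diam y(I)<\rho_1$.}

Otherwise we can shorten $I$ so that $\rho_1\le\diam y(I)\le\rho_1+40$. Let $I_j$ consist of the points of $I$ at distance at least $20S_j$ from both ends. Then $I_0$ is nonempty, and it contains times $t_0,t_1$ with
\[
d(y(t_0),y(t_1))\ge\rho_1-840K>2r+60K.
\]
Choose $p$ with $a_p(\Phi_{t_0}y)=1$. Then $e_{p,0}(t_0)=1$, while $e_{p,0}(t_1)=0$ by Proposition \ref{P:select}(2).

On $I_j$ we have $|e'_{p,j}|\le2\theta_j/S_j$. Indeed, suppose this fails at $t\in I_j$. By \eqref{e:smooth}, $|e'_{p,j}|\ge\theta_j/S_j$ on $[t,t+\theta_jS_j/c]$. On this interval $e_{p,j}$ changes by at least $\omega_j$, and $r_j\le\diam y(I)$. So the interval contains a mark.

Let $n$ be the largest index with $I_n\neq\emptyset$. For $j<n$, every $t\in I_j$ is within $20S_j$ of some $t'\in I_{j+1}$, and the $S_{j+1}$-neighbourhood of $t'$ lies in $I_j$. Hence
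\[
|e_{p,j+1}(t')-e_{p,j}(t)|\le44\theta_j.
\]
Since $|I_n|<40S_n$, the function $e_{p,n}$ varies by at most $80\theta_n$ on $I_n$. Moving both $t_0$ and $t_1$ into $I_n$ in this way gives $1\le88\sum_j\theta_j<1$, a contradiction.

\medskip
\textit{Claim 2. If every point of $I$ is within $L$ of a weak mark, then $\diam y(I)\le\rho_0$.}

Suppose not. Then $\ell=|I|\ge K\ge L$. Let $I'$ be the $L$-neighbourhood of $I$. A weak mark in $I'$ of type $(p,j)$ with $S_j\ge\ell$ would give $\diam y(I)\le2(\rho_1+121)\le\rho_0$. So only scales with $S_j<\ell$ occur in $I'$. In the following count all implied constants are absolute.

For such $j$, cover $I'$ by $O(\ell/S_j)$ intervals $J$ of length $S_j$. From $e'_{p,j}=\chi_j'*e_{p,j-1}$ and \eqref{e:smooth} we obtain
\[
\sum_p\max_J|e'_{p,j}|=O(\delta K/S_j).
\]
So $J$ contains weak marks of type $(p,j)$ for only $O(\delta K/\theta_j)$ indices $p$. Fix one of them, and divide $J$ into $O(1/\theta_j)$ pieces of length at most $\theta_jS_j/(4c)$. On a piece containing a weak mark of this type, $e_{p,j}$ is monotone with $|e'_{p,j}|\ge\theta_j/(4S_j)$. The weak marks of this type in the piece therefore lie in $O(1/\omega_j)$ intervals of length at most $8/\theta_j$.

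Altogether, the $L$-neighbourhood of the set of weak marks in $I'$ has measure
\[
O\Big(\sum_j\frac{\ell}{S_j}\cdot\frac{\delta K}{\theta_j}\cdot\frac1{\theta_j^3}\cdot\frac{L}{\theta_j}\Big)
=O\Big(\delta L\ell\sum_j2^{-j}\theta_j^{-5}\Big)=O(\delta L\ell).
\]
We choose $\delta$ to be a small enough multiple of $1/L$ that this is less than $\ell$. Then the neighbourhood cannot contain $I$, a contradiction.
\end{proof}

\section{Excision over the space of paths}\label{S:excision}

We return to the setting of Theorem \ref{T:graph} and fix the absolute constants
\[
\alpha=3\alpha_0,\qquad c_1=\alpha+1,\qquad L=6c_1+2.
\]
Let $\rho_0=\rho_0(D,L)$ and $\rho=2\rho_0+81$. The quotient $Q=\Gamma\backslash X$ is a finite connected graph of degree at most $D$. A path $y$ in $X$ projects to a path $\bar y$ in $Q$.

\begin{Def}
For $v\in Q$, let $\Sigma_v$ be the $\Gamma$-set of components of the subgraph of $X$ spanned by the preimage of the ball $B(v,\rho_0+40)$. Let $\Sigma$ be the join of the sets $\Sigma_v$ over all $v\in Q$. For $x\in X$ with image $v$, let $\xi(x)\in\Sigma_v$ be the component containing $x$.
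\end{Def}

\begin{Lem}\label{L:sigma}
The complex $\Sigma$ is finite-dimensional, and its isotropy groups lie in $\mathcal F_\rho$. If $y\in Y(X)$ and $\diam\bar y(I)\le\rho_0$ for an interval $I$, then $\xi(y(I))$ spans a simplex.
\end{Lem}

\begin{proof}
An element that preserves a simplex fixes its vertices. A component in $\Sigma_v$ contains a lift $x$ of $v$. If $\gamma$ preserves the component, join $x$ to $\gamma x$ by an edge path inside it. Each vertex of this edge path is within $\rho_0+40$ of some translate $\gamma_ix$. We take the first $\gamma_i$ to be $1$ and the last to be $\gamma$. Consecutive translates are within $\rho$ of each other, so $\gamma\in\Gamma_\rho(x)$.

For the last statement, suppose $\bar y(s)=\bar y(t)=v$ with $s,t\in I$. Sample $y$ between $s$ and $t$ at times at most $1$ apart, and join consecutive values by geodesics. These have length at most $40$, so they lie over $B(v,\rho_0+40)$. Hence $\xi(y(s))=\xi(y(t))$.
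\end{proof}

\begin{Prop}\label{P:maps}
For every $\eta>0$ there are $\eps>0$, a $\Gamma$-invariant function $h\colon Y(X)\to[0,L]$, and $\Gamma$-maps
\[
q_+\colon\{h\ge1\}\longrightarrow\Sigma,\qquad q_-\colon\{h\le L-1\}\longrightarrow\Sigma
\]
such that the following hold for all $(\alpha,\eps)$-close pairs $(y,y')$:
\begin{enumerate}
\item $|h(y)-h(y')|\le c_1$,
\item if $h\ge L/2-c_1$ at $y$ or at $y'$, then $\|q_+(y)-q_+(y')\|_1\le\eta$,
\item if $h\le L/2+c_1$ at $y$ or at $y'$, then $\|q_-(y)-q_-(y')\|_1\le\eta$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $S\ge2\alpha$ with $32\alpha/S\le\eta/2$, and pull back the function $h$ of Theorem \ref{T:height} to $Y(X)$. For $h(y)\ge1$, let $m_y(s)$ be the minimum of $1$ and of the values $h(\Phi_\sigma y)$ for $\sigma$ between $0$ and $s$. Put
\[
k_y(s)=m_y(s)\max(0,1-2|s|/S),\qquad
q_+(y)=\frac{\int k_y(s)\,\xi(y(s))\,ds}{\int k_y(s)\,ds}.
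\]
The set where $k_y>0$ is an interval of length at most $S$ on which $h>0$. By Theorem \ref{T:height} and Lemma \ref{L:sigma}, $q_+(y)$ is a point of $\Sigma$.

Suppose $|t|\le S/2$ and $h\ge1$ along the flow from $y$ to $\Phi_ty$. Then $m_{\Phi_ty}(s-t)=m_y(s)$. Since $m_y$ is nonincreasing as $s$ moves away from $0$,
\[
\int|k_{\Phi_ty}(s-t)-k_y(s)|\,ds\le\frac{2|t|}S\int_{-S}^Sm_y\le\frac{8|t|}S\int_{-S/4}^{S/4}m_y\le\frac{16|t|}S\int k_y.
\]
Hence $\|q_+(\Phi_ty)-q_+(y)\|_1\le32|t|/S$. Define $q_-$ in the same way, using $L-h$ in place of $h$.

The maps $h$ and $q_\pm$ are continuous and equivariant on closed cocompact subsets of $Y(X)$, so they are uniformly continuous. This gives (1) for small $\eps$. In the situation of (2), both $h(y)$ and $h(y')$ are at least $c_1+1$. So $y'$ and all $\Phi_ty$ with $|t|\le\alpha$ lie in the domain of $q_+$, and (2) holds for small $\eps$. Statement (3) is symmetric.
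\end{proof}

It remains to stretch an automorphism in the direction of $h$, so that $q_-$ and $q_+$ can be joined slowly.

\begin{proof}[Proof of Theorem \textup{\ref{T:graph}}]
Let $\eta>0$, and apply Proposition \ref{P:maps}. By Theorem \ref{T:transfer} we may replace $\phi$ with an automorphism of a geometric module $V$ over $Y(X)$ that is controlled by a reflexive relation whose threefold composite consists of $(\alpha,\eps)$-close pairs.

Let $V_i$ be spanned by the basis elements with $L/2+(i-1)c_1<h\le L/2+ic_1$. Then $\phi^{\pm1}(V_i)\subset V_{i-1}\oplus V_i\oplus V_{i+1}$. Put $W=V_0\oplus V_1$, and let $\pi$ be the projection onto $V_{\ge1}$. The idempotent $\phi\pi\phi^{-1}$ is zero on $V_{\le-1}$ and the identity on $V_{\ge2}$. Its image lies in $V_{\ge0}$ and its kernel in $V_{\le1}$, so it restricts to an idempotent $e$ of $W$. With $e_0=\pi|_W$ we have
\begin{equation}\label{e:split}
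\begin{aligned}
\phi(V_{\le0})&=V_{\le-1}\oplus(1-e)W, &\qquad \phi(V_{\ge1})&=eW\oplus V_{\ge2},\\
V_{\le0}&=V_{\le-1}\oplus(1-e_0)W, & V_{\ge1}&=e_0W\oplus V_{\ge2}.
\end{aligned}
\end{equation}

Let $n$ be even with $2/(n+1)\le\eta$. Add to $V$ copies $W^1,\dots,W^n$ of $W^0=W$, and extend $\phi$ by the identity. For an idempotent $g$ of $W$, let $\sigma_g$ send each $gW^j$ to $gW^{j+1}$, with indices modulo $n+1$. Let it be the identity on all $(1-g)W^j$, on $V_{\le-1}$ and on $V_{\ge2}$. This is an even permutation of copies of a projective module, so $[\sigma_g]=0$. Therefore
\[
\psi=\sigma_{e_0}\sigma_e^{-1}\phi
\]
has the same class as $\phi$.

Assign level $0$ to $V_{\le0}$, level $j$ to $W^j$ for $1\le j\le n$, and level $n+1$ to $V_{\ge1}$. The map $\sigma_g$ sends
\[
W^0\to(1-g)W^0\oplus W^1,\quad W^j\to W^j\oplus W^{j+1}\ \ (0<j<n),\quad W^n\to W^n\oplus gW^0.
\]
Its inverse fixes $(1-g)W^0$, sends $gW^0$ into $W^n$, and sends $W^j$ into $W^{j-1}\oplus W^j$ for $j\ge1$. Together with \eqref{e:split}, this shows that $\psi$ and $\psi^{-1}$ change levels by at most one.

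Each basis element is a copy of one in $V$, and so has an associated path $y$. If its level is $j$, place it at the point
\[
\Big(1-\frac j{n+1}\Big)q_-(y)+\frac j{n+1}\,q_+(y)
\]
of the join $\Sigma*\Sigma$ of two copies of $\Sigma$. This makes sense because $h(y)\ge L/2-c_1$ when $j\ge1$, and $h(y)\le L/2+c_1$ when $j\le n$. The blocks of $\psi^{\pm1}$ are sums of products of coordinate projections and at most three factors $\phi^{\pm1}$. So they relate only $(\alpha,\eps)$-close paths. By Proposition \ref{P:maps}, $\psi$ is bounded by $2\eta$ over $\Sigma*\Sigma$.

The complex $\Sigma*\Sigma$ does not depend on $\eta$, and its isotropy groups lie in $\mathcal F_\rho$. For small $\eta$, Theorem \ref{T:thin} completes the proof.
\end{proof}

\section{Foliated control over closed manifolds}

\subsection{The foliated control theorem}

Let $M$ be a closed connected manifold with a smooth foliation of any dimension and a Riemannian metric $g$. Let $\Gamma=\pi_1M$, and lift the foliation and the metric to the universal cover $\tM$.

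\begin{Def}
Two points of $\tM$ are \emph{$(\alpha,\eps)$-close} if they lie within $\eps$ of the two ends of a curve of length at most $\alpha$ in a leaf. An \emph{$(\alpha,\eps)$-automorphism} over $\tM$ is one controlled by this relation.

The \emph{leaf groups} are the stabilizers in $\Gamma$ of the leaves of $\tM$. Up to conjugacy they are the images in $\Gamma$ of the fundamental groups of the leaves of $M$. Let $\mathcal L$ be the family of their subgroups.
\end{Def}

For $0<\eps\le1$ consider the metric $g_\eps(v,v)=g(v,v)+\eps^{-2}g(v^\perp,v^\perp)$, where $v^\perp$ is the component of $v$ normal to the leaves. Roe \cite{Roe} used such metrics to relate foliations to coarse geometry. Let $d_\eps$ be the associated distance. Points that are $(\alpha,\eps)$-close have $d_\eps\le\alpha+3$.

Fix finitely many foliation charts, each relatively compact in a larger one. Choose $r_0\le1$ so that every closed $g$-ball of radius $r_0$ in $\tM$ lies in a lift of one of these charts, and so that every $\gamma\ne1$ moves all points by more than $r_0$.

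\begin{Lem}\label{L:pack}
For every $A$ there is $D$, independent of $\eps$, such that every $r_0$-separated subset of a ball of radius $A$ in $(\tM,d_\eps)$ has at most $D$ points.
\end{Lem}

\begin{proof}
In a chart with leaf coordinates $u$ and transverse coordinates $z$, the metric $g_\eps$ is equivalent to the flat metric $du^2+\eps^{-2}dz^2$, with constants independent of $\eps$. Since $g_\eps\ge g$, every $d_\eps$-ball of radius $r\le r_0$ lies in a chart. Its $g_\eps$-volume is therefore comparable to $r^{\dim M}$, uniformly in $\eps$. So there is $N$, independent of $\eps$, such that every ball of radius $r_0/2$ is covered by $N$ balls of radius $r_0/4$. As $d_\eps$ is a length metric, induction shows that every ball of radius $(k+1)r_0/4$ is covered by $N^k$ such balls. Each of them contains at most one point of the separated set.
\end{proof}

\begin{Lem}\label{L:leaf}
For every $A$ and all sufficiently small $\eps$, each of the sets $\{\gamma\mid d_\eps(x,\gamma x)\le A\}$, $x\in\tM$, is contained in a leaf group.
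\end{Lem}

\begin{proof}
Otherwise there are counterexamples $(\eps_i,x_i)$ with $\eps_i\to0$. After translating and passing to a subsequence, $x_i\to x$. Since $g_\eps\ge g$, the sets in question lie in one finite subset of $\Gamma$, so we may assume they all equal one set $\Lambda$. For $\gamma\in\Lambda$ there are curves from $x_i$ to $\gamma x_i$ of $g$-length at most $A$ and normal length at most $\eps_iA$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a curve from $x$ to $\gamma x$. Its transverse coordinates are locally constant in every chart, so it lies in a leaf. Thus all of $\Lambda$ preserves the leaf through $x$, a contradiction.
\end{proof}

\begin{Thm}[Foliated control]\label{T:fol}
For every $\alpha$ there is $\eps>0$ such that, for every ring $R$, the class in $K_1(R[\Gamma])$ of every $(\alpha,\eps)$-automorphism over $\tM$ is assembled from $\mathcal L$.

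More generally, given $A\ge1$, this conclusion holds for all sufficiently small $\eps$ and all automorphisms bounded by $A$ in the metric $d_\eps$.
\end{Thm}

\begin{proof}
It suffices to prove the second statement. Let $X\subset\tM$ be the preimage of a maximal $r_0$-separated subset of $(M,d_\eps)$. It is $r_0$-separated and $r_0$-dense, and $\Gamma$ acts on it freely with finitely many orbits. Join two points of $X$ by an edge when $d_\eps\le A+2$. This graph is connected. By Lemma \ref{L:pack} its degree is at most a number $D$ that does not depend on $\eps$.

Move the basis elements equivariantly to points of $X$ within distance $r_0$. The automorphism becomes bounded by $1$ over the graph. By Theorem \ref{T:graph} its class is assembled from $\mathcal F_\rho$, where $\rho=\rho(D)$ does not depend on $\eps$. The generators of $\Gamma_\rho(x)$ satisfy $d_\eps(x,\gamma x)\le\rho(A+2)$. So $\mathcal F_\rho\subset\mathcal L$ for small $\eps$, by Lemma \ref{L:leaf}.
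\end{proof}

\subsection{Whitehead torsion}

\begin{Def}
Let $N$ be a compact polyhedron. A map $f\colon N\to M$ is an \emph{$(\alpha,\eps)$-equivalence} if there are a map $f'\colon M\to N$ and homotopies $ff'\simeq1$ and $f'f\simeq1$ with the following property. Every track of the first homotopy, and the image under $f$ of every track of the second, lifts to a curve in $\tM$ any two of whose points are $(\alpha,\eps)$-close.

A smooth $h$-cobordism on $M$ is \emph{$(\alpha,\eps)$-controlled} if some retraction of it onto $M$ is an $(\alpha,\eps)$-equivalence.
\end{Def}

\begin{Thm}\label{T:tors}
For every $\alpha$ there is $\eps>0$ such that the Whitehead torsion of every $(\alpha,\eps)$-equivalence $f\colon N\to M$ lies in the image of
\[
H_1^\Gamma(E_{\mathcal L}\Gamma;\mathbf K_\ZZ)\longrightarrow K_1(\ZZ[\Gamma])\longrightarrow\Wh(\Gamma).
\]
\end{Thm}

\begin{proof}
Replace the second homotopy by the usual concatenation $f'f\simeq f'ff'f\simeq f'f\simeq1$. Then both homotopies lift to equivariant homotopies ending at the identity, for one choice of lifts of $f$ and $f'$. The tracks, measured in $\tM$, have $d_\eps$-diameter at most $5(\alpha+3)$. Choose triangulations that are fine with respect to $d_\eps$. Simplicial approximation and Lemma \ref{L:cone} represent the torsion by an isomorphism $\theta\colon V\to V'$ of geometric $\ZZ[\Gamma]$-modules over $\tM$. It is bounded in $d_\eps$ by a number $A$ that depends only on $\alpha$.

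The modules have the same rank, so there is an equivariant bijection between their bases. Join the positions of matched elements, equivariantly, by finite chains of points with steps of $d_\eps$-length at most $1$. Let $V''$ have one basis element for each intermediate point of each chain. Shifting along the chains gives an isomorphism $\zeta\colon V'\oplus V''\to V\oplus V''$ that is bounded by $1$ and has trivial Whitehead torsion. Apply Theorem \ref{T:fol} to the automorphism $\zeta\circ(\theta\oplus1)$, which is bounded by $A+1$.
\end{proof}

A \emph{leafwise homotopy equivalence} between closed foliated manifolds is a continuous map that sends leaves into leaves and has a homotopy inverse of the same kind, through homotopies whose tracks lie in leaves.

\begin{Cor}\label{C:simple}
Suppose that $\Wh(H)$, $\widetilde K_0(\ZZ[H])$ and $K_i(\ZZ[H])$ for $i<0$ vanish for every $H\in\mathcal L$.
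\begin{enumerate}
\item For every $\alpha$ there is $\eps>0$ such that every $(\alpha,\eps)$-equivalence to $M$ is simple. If $\dim M\ge5$, every $(\alpha,\eps)$-controlled $h$-cobordism on $M$ is a product.
\item Every leafwise homotopy equivalence from a closed smooth foliated manifold to $M$ is simple.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $\mathbf{Wh}$ be the spectrum over the orbit category whose value at $\Gamma/H$ is the cofibre of $BH_+\wedge\mathbf K(\ZZ)\to\mathbf K(\ZZ[H])$. For $H\in\mathcal L$ its homotopy groups vanish in degrees at most $1$. Hence $H_1^\Gamma(E_{\mathcal L}\Gamma;\mathbf{Wh})=0$. The map in Theorem \ref{T:tors} factors through this group. Together with the $s$-cobordism theorem this proves (1).

In (2), the tracks measured in $M$ lie in leaves. By uniform continuity, each is a union of a bounded number of arcs contained in foliation charts. Such an arc lies in a single plaque. So there is $\alpha$ for which the map is an $(\alpha,\eps)$-equivalence for every $\eps>0$.
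\end{proof}

The hypothesis holds if the leaves are simply connected. It also holds if each leaf group is torsion-free and embeds in a hyperbolic or a CAT(0) group, by \cite{BLR,BL}. No condition is placed on $\Gamma$.

\subsection{Flows in infinite dimensions}

The manifold entered only through Lemmas \ref{L:pack} and \ref{L:leaf}. The transfer shows that a finiteness property like the first of these is needed, even when the leaves are the orbits of a flow.

\begin{Ex}\label{E:inf}
Let $\Gamma=\ZZ/2\times\ZZ/2$, and let $X$ be the complete graph on $\Gamma$. Then $Y(X)$ is a compact metric space with a flow and a commuting free $\Gamma$-action. The stabilizer of a flow line embeds in a quotient of $\RR$ by a closed subgroup, so it is cyclic.

Let $R=\CC[t,t^{-1}]$, $p=\frac14\sum_\gamma\gamma$ and $\phi=tp+1-p$. By Theorem \ref{T:transfer}, the class $[\phi]$ is represented, modulo $[-1]$, by an $(\alpha_0,\eps)$-automorphism over $Y(X)$ for every $\eps>0$. Nevertheless it is not assembled from cyclic subgroups. Indeed, the Bass--Heller--Swan projection $K_1(R[\Gamma])\to K_0(\CC[\Gamma])$ is compatible with assembly, and complex group algebras of finite groups have no negative $K$-theory. So the projection takes assembled classes to combinations of representations induced from cyclic subgroups, all of which have even dimension. It takes $[\phi]$ to the trivial representation, of dimension one.
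\end{Ex}

\end{document}
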